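\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\p}{\partial}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bL}{{\underline{L}}}
\newcommand{\balpha}{\underline{\alpha}}
\newcommand{\bE}{\underline{\mathcal{E}}}
\newcommand{\sD}{\slashed{D}}
\newcommand{\sLap}{\slashed{\Delta}}
\newcommand{\se}{\slashed{\epsilon}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ad}{ad}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
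\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Yang-Mills fields on black holes]{Asymptotic behavior of Yang-Mills fields on Schwarzschild and Reissner-Nordstr\"om black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yang-Mills fields outside a Schwarzschild black hole are known to exist globally, but decay has been proved only in spherical symmetry and without electric charge. We prove decay for small data with no symmetry and with charge, for any compact gauge group. The result holds on Schwarzschild and on every Reissner-Nordstr\"om black hole, including the extremal one. At timelike infinity the potential converges to a Coulomb solution, whose charge is given by an integral over null infinity. As in the work of Candy-Kauffman-Lindblad on the Maxwell-Klein-Gordon system, the long range effect of the charge is only a phase. Here the phase is parallel transport, and we find a covariant wave equation in which the charge has no other linear effect.
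\end{abstract}

\maketitle

\section{Introduction}

Let $G\subset U(d)$ be a compact Lie group, with Lie algebra $\fg$ and invariant inner product $-\operatorname{tr}(\xi\xi')$. The Yang-Mills equations for a $\fg$-valued one-form $A$ are
\begin{equation}\label{eq:YM}
D^\mu F_{\mu\nu}=0,\qquad F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu+[A_\mu,A_\nu],\qquad D_\mu=\nabla_\mu+[A_\mu,\,\cdot\,].
\end{equation}
They are invariant under the gauge transformations $A\mapsto h^{-1}Ah+h^{-1}dh$. We study them on the fixed background
\[
g=-\Omega^2dt^2+\Omega^{-2}dr^2+r^2d\omega^2,\qquad \Omega^2=1-\frac{2M}{r}+\frac{Q^2}{r^2},\qquad r>r_+=M+\sqrt{M^2-Q^2},
\]
where $M>0$ and $|Q|\le M$. The case $Q=0$ is Schwarzschild, and $|Q|=M$ is extremal Reissner-Nordstr\"om. The radius $r_0$ of the photon sphere is the larger root of $r^2-3Mr+2Q^2$. Define $x\in\RR$ by $dx=\Omega^{-2}dr$ and $x(r_0)=0$. Since \eqref{eq:YM} is conformally invariant, we may work with the product metric
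\begin{equation}\label{eq:product}
r^{-2}g=V(x)(-dt^2+dx^2)+d\omega^2,\qquad V=\Omega^2/r^2 .
\end{equation}

We use the null frame and the optical functions
\[
L=\p_t+\p_x,\qquad \bL=\p_t-\p_x,\qquad u=t-x,\qquad v=t+x,\qquad \tau=t-|x|=\min(u,v).
\]
Indices $B,C$ refer to the \emph{unit} sphere, with area form $\se_{BC}$, and $\sD$ is the gauge covariant derivative on it. The null components of the curvature are defined by
\[
\alpha_B=F_{LB},\qquad \balpha_B=F_{\bL B},\qquad F_{tx}=V\rho,\qquad F_{BC}=\sigma\,\se_{BC}.
\]
Thus for large $r$ the components of $F$ in a $g$-orthonormal frame have sizes $r^{-1}|\alpha|$, $r^{-1}|\balpha|$, $r^{-2}|\rho|$ and $r^{-2}|\sigma|$. We also set
\[
\phi=(\rho,\sigma),\qquad \psi=\sD\phi=(\sD\rho,\sD\sigma).
\]

Small solutions need not tend to zero. For every $\q\in\fg$ there is a stationary \emph{Coulomb solution}
\[
A=\frac{\q}{r}\,dt,\qquad \rho=\q,\qquad \alpha=\balpha=0,\qquad \sigma=0,
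\]
with \emph{charge} $\q$. If $G$ is abelian the charge is conserved, and the Coulomb solution can be subtracted. In general the radiation itself carries charge, so the final charge is one of the unknowns.

Data at $t=0$ consist of $(A_x,A_B)$ and $(\rho,F_{tB})$, subject to the constraint
\begin{equation}\label{eq:constraint}
D_x\rho+\sD^BF_{tB}=0 .
\end{equation}
By the theorem of Chru\'sciel-Shatah \cite{CS97}, smooth data satisfying the constraint on a Cauchy surface of a four dimensional globally hyperbolic spacetime have a smooth global solution. This is the only fact about the Yang-Mills evolution that we quote.

\subsection{Results}
On Minkowski space global existence is due to Eardley-Moncrief \cite{EM82}, and decay of small solutions to Choquet-Bruhat and Christodoulou \cite{CBC81}. On black holes the abelian case is well understood, see Blue \cite{B08}, Sterbenz-Tataru \cite{ST15}, Andersson-Blue \cite{AB15}, Andersson-B\"ackdahl-Blue \cite{ABB16} and Pasqualotto \cite{P19a}. Nonlinear abelian models were studied in Pasqualotto \cite{P19b}, Van de Moortel \cite{V22} and Gunara-Mulyanto-Akbar \cite{GMA26}.

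For non-abelian groups the closest result is that of Ghanem-H\"afner \cite{GH18}. They proved decay on Schwarzschild for small energy $SU(2)$ fields that are spherically symmetric and purely magnetic. The equations then reduce to one scalar wave equation in $1+1$ dimensions, and there is no charge. This equation was studied numerically in \cite{BRZ10}, and on the extremal background in \cite{BK16}. It has infinitely many stationary solutions, see H\"afner-Huneau \cite{HH19}, so a smallness condition is necessary. Without symmetry the problem has, to our knowledge, remained open. The obstacle, discussed by Ghanem \cite{G14}, is a Morawetz estimate for $\rho$ and $\sigma$, whose equations no longer decouple.

Here we solve the small data problem. Our asymptotic statements are modeled on those of Candy-Kauffman-Lindblad \cite{CKL19}. They showed for the Maxwell-Klein-Gordon system that the long range effect of the charge on the scalar field is removed by a logarithmic phase. They also showed that the limit of the potential at timelike infinity is determined by the integral of the current over null infinity. Both statements have counterparts below.

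Write $\lr{s}=1+|s|$ and $s_\pm=\max(\pm s,0)$. For a $\fg$-valued tensor $\xi$ on the sphere at $(t,x)$ let
\[
\|\xi\|_j^2=\sum_{i\le j}\int_{\Sp}|\sD^i\xi|^2\,dS(\omega),\qquad \|\xi\|=\|\xi\|_0,\qquad \|\xi\|_\infty=\sup_{\Sp}|\xi| .
\]
These norms are gauge invariant functions of $(t,x)$. Fix
\begin{equation}\label{eq:param}
0<\gamma\le \tfrac18,\qquad k\in\mathbb{N}\ \text{ with }\ k\ge 5/\gamma,\qquad n=2k+2 .
\end{equation}
We assume that the data are smooth, satisfy \eqref{eq:constraint}, and that at $t=0$
\begin{equation}\label{eq:data}
\|\phi\|_n\le\epsilon,\qquad \|\alpha\|_n+\|\balpha\|_n+V^{1/2}\|\psi\|_{n-1}\le \epsilon\,\lr{x}^{-3/2}.
\end{equation}
No decay is required of $\rho$, so the data may be charged. All constants depend only on $M,Q,G,\gamma$ and $k$.

\subsubsection{Decay of the curvature}

\begin{Theorem}\label{thm:decay}
Assume \eqref{eq:param} and \eqref{eq:data}, with $\epsilon$ sufficiently small. Then in the region $t\ge0$, $v\ge0$ we have $|\rho|\lesssim\epsilon$ and
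\begin{gather}
|\alpha|\lesssim \epsilon\, r^{-1/2}\lr{v}^{-1+2\gamma},\qquad |\balpha|\lesssim\epsilon\,\lr{u}^{-1+2\gamma},\label{eq:decayalpha}\\
|\sigma|+|\psi|\lesssim \epsilon\,\lr{\tau}^{-1+2\gamma}\min\big(\lr{x},\lr{\tau}\big)^{1/2}.\label{eq:decaypsi}
\end{gather}
Suppose in addition that $|Q|<M$, and that $\|\balpha\|_5\le\epsilon V^{1/2}$ for $t=0$, $x\le0$. Then
\begin{equation}\label{eq:horizon}
|\alpha|+\Omega^{-2}|\balpha|+|\sigma|+|\psi|\lesssim\epsilon\,\lr{v}^{-1+2\gamma}\qquad\text{for}\quad r_+<r\le r_0,\quad v\ge0 .
\end{equation}
\end{Theorem}

The additional hypothesis holds for small data that are smooth at the bifurcation sphere. The components in \eqref{eq:horizon} are those of a frame that is regular at the future event horizon.

\subsubsection{Asymptotics at null infinity}
In the next two theorems we write $A=A_udu+A_vdv+A_Bd\omega^B$.

\begin{Theorem}\label{thm:null}
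Assume \eqref{eq:param} and \eqref{eq:data}, with $\epsilon$ sufficiently small. After a $C^1$ gauge transformation we have $A_v=0$ and $|A_u|\lesssim\epsilon/r$, and the limits
\[
\mc{A}_B(u,\omega)=\lim_{v\to\infty}A_B,\qquad \rho_\infty(u,\omega)=\lim_{v\to\infty}\rho
\]
exist. For $t\ge0$, $v\ge0$ we have
\begin{equation}\label{eq:nullrate}
|A_B-\mc{A}_B|+|\rho-\rho_\infty|\lesssim\epsilon\,\lr{v}^{-1/2+2\gamma},\qquad |\balpha_B-2\p_u\mc{A}_B|\lesssim\epsilon/r .
\end{equation}
Moreover, with $\slashed\nabla$ the Levi-Civita connection of $\Sp$,
\begin{equation}\label{eq:balance}
\p_u\rho_\infty=\slashed\nabla^B\p_u\mc{A}_B+\mc{J},\qquad\text{where}\quad \mc{J}=[\mc{A}^B,\p_u\mc{A}_B].
\end{equation}
\end{Theorem}

\subsubsection{Asymptotics at timelike infinity}

\begin{Theorem}\label{thm:interior}
The gauge in Theorem \ref{thm:null} can be chosen so that, for some $\q\in\fg$ with $|\q|\lesssim\epsilon$,
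\begin{equation}\label{eq:coulombrate}
|rA_u-\q|+|A_B|+|\rho-\q|\lesssim\epsilon\,\lr{\tau}^{-1/2+2\gamma}\qquad\text{for}\quad\tau\ge0 .
\end{equation}
For every $u_0\in\RR$ the final charge satisfies
\begin{equation}\label{eq:finalcharge}
\q=\frac1{4\pi}\int_{\Sp}\rho_\infty(u_0,\omega)\,dS(\omega)+\frac1{4\pi}\int_{u_0}^\infty\!\int_{\Sp}\mc{J}(u,\omega)\,dS(\omega)\,du .
\end{equation}
\end{Theorem}

\begin{Remark}
Let $d\ell=r^{-1}dx$, normalized so that $\ell=\ln r+O(1/r)$. The gauge transformation $h=e^{\q\ell}$ takes $\q\,du/r$ to $\q\,dt/r$. Theorem \ref{thm:interior} therefore says that the family of small Coulomb solutions is asymptotically stable. In the new gauge $A_B$ behaves at null infinity like $e^{-\q\ln r}\mc{A}_B\,e^{\q\ln r}$. This is the non-abelian form of the phase correction in \cite{CKL19}.
\end{Remark}

\begin{Remark}
We do not claim that the rates are sharp. In the extremal case we do not bound $\Omega^{-2}\balpha$ at the horizon. Rotating black holes are not treated.
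\end{Remark}

\subsection{Outline of paper}
Section \ref{sec:structure} derives the wave equation for $\psi$ and describes the proof. Section \ref{sec:sphere} contains the estimates on the spheres, and Section \ref{sec:data} the data and the bootstrap assumptions. The energy and Morawetz estimates are proved in Section \ref{sec:energy}. Theorems \ref{thm:decay}, \ref{thm:null} and \ref{thm:interior} are proved in Sections \ref{sec:decay}, \ref{sec:null} and \ref{sec:interior}. The appendix collects the properties of $V$ that we use.

\section{The null structure of the equations and the charge}\label{sec:structure}

\subsection{The equations in the null frame}
For a one-form $\xi$ on the sphere let $(\star\xi)_B=\se_{BC}\xi^C$, $\dv\xi=\sD^B\xi_B$ and $\curl\xi=\se^{BC}\sD_B\xi_C$. Let $\sLap=\sD^B\sD_B$. We write $\xi*\xi'$ for any bilinear expression formed with the bracket and contractions with the round metric and $\se$.

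In the metric \eqref{eq:product}, the equations \eqref{eq:YM} consist of \eqref{eq:constraint} and
\[
D_t\rho=-\sD^BF_{xB},\qquad D_tF_{tB}-D_xF_{xB}=-V(\star\sD\sigma)_B .
\]
The Bianchi identity gives $D_tF_{xB}-D_xF_{tB}=-V\sD_B\rho$, as well as two equations for $\sigma$. In the null frame these become
\begin{equation}\label{eq:null}
\begin{aligned}
D_L\rho&=-\dv\alpha, & D_L\sigma&=\curl\alpha, & D_\bL\alpha&=-V(\sD\rho+\star\sD\sigma),\\
D_\bL\rho&=\dv\balpha, & D_\bL\sigma&=\curl\balpha, & D_L\balpha&=V(\sD\rho-\star\sD\sigma).
\end{aligned}
\end{equation}
Since the metric is a product, on tensors of any rank on the spheres we have
\begin{equation}\label{eq:comm}
[D_L,\sD_B]=\ad\alpha_B,\qquad [D_\bL,\sD_B]=\ad\balpha_B,\qquad [D_t,D_x]=V\ad\rho .
\end{equation}

\subsection{The wave equation for $\psi$}
On $\fg$-valued one-forms define
\[
H=1-\sLap,\qquad W=D_t^2-D_x^2,\qquad P=W+VH .
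\]
We have $D_\bL D_L=W+V\ad\rho$ and $D_LD_\bL=W-V\ad\rho$. Commuting both with $\sD$, averaging, and using the last column of \eqref{eq:null} gives
\begin{equation}\label{eq:Wcomm}
[W,\sD]\xi=[\balpha,D_L\xi]+[\alpha,D_\bL\xi]-V[\star\sD\sigma,\xi].
\end{equation}

\begin{Lemma}\label{lem:wave}
We have
\begin{equation}\label{eq:wave}
P\psi=2V[\sigma,\star\psi]+\alpha*\sD\balpha+\balpha*\sD\alpha .
\end{equation}
\end{Lemma}

\begin{proof}
For a scalar $\xi$ we have $\curl\sD\xi=\dv\star\sD\xi=[\sigma,\xi]$ and $\curl\star\sD\xi=-\sLap\xi$. Applying $D_\bL$ to the first two equations of \eqref{eq:null} therefore gives
\[
D_\bL D_L\rho=V\sLap\rho+[\alpha^B,\balpha_B],\qquad D_\bL D_L\sigma=V\sLap\sigma+V[\rho,\sigma]+\se^{BC}[\balpha_B,\alpha_C].
\]
Hence $(W-V\sLap)\phi=\alpha*\balpha$. The unit sphere has Gauss curvature one, so for a scalar $\xi$
\[
H\sD\xi=-\sD\sLap\xi+2[\sigma,\star\sD\xi]+[\star\sD\sigma,\xi].
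\]
After multiplication by $V$, the last term cancels the last term of \eqref{eq:Wcomm}. Thus
\[
P\sD\xi=\sD(W-V\sLap)\xi+[\balpha,D_L\xi]+[\alpha,D_\bL\xi]+2V[\sigma,\star\sD\xi].
\]
Take $\xi=\phi$ and use \eqref{eq:null}.
\end{proof}

\subsection{The role of the charge}
This subsection is only motivation. The quantity $\psi$ vanishes on every Coulomb solution, so we can work with it without knowing the final charge. If $P$ is expanded around $A=\q\,dt/r$, it contains the term $2r^{-1}[\q,\p_t\psi]$. Its coefficient is not integrable along outgoing light rays, and does not vanish at the photon sphere. It is the analog of the term that is removed in \cite{CKL19} by an integrating factor of modulus one. We keep it inside the covariant derivative, which amounts to using parallel transport as the integrating factor. The energy identities then see only the curvature $V\rho$, which is small and of short range.

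For this to work the charge should have no other linear effect. That is the content of Lemma \ref{lem:wave}: no undifferentiated $\rho$ appears on the right of \eqref{eq:wave}. An undifferentiated $\sigma$ does appear, but it is controlled by $\psi$, because there are no small magnetic charges.

\subsection{Key steps in the proof of Theorem \ref{thm:decay}}

\textbf{Step 1:} Elliptic estimates on the spheres bound $\sigma$, $\alpha$ and $\balpha$ by $\psi$, $D_L\psi$ and $D_\bL\psi$. This closes \eqref{eq:wave}, and its main nonlinear term becomes a null form in $1+1$ dimensions. We commute only with $H$.

\textbf{Step 2:} We prove a Morawetz estimate and $r^p$ weighted estimates for $P$. The decomposition into spherical harmonics is replaced by the inequality $H\ge15/8$, which holds for any connection of small curvature.

\textbf{Step 3:} At low order these estimates give decay, with a loss of derivatives due to trapping. At top order they give boundedness of the energy with the weakest weight.

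\textbf{Step 4:} We interpolate, and integrate the transport equations for $\alpha$ and $\balpha$. This closes the bootstrap argument.

Several tools are borrowed. In the abelian case the equation for $\phi$ is that of Fackerell-Ipser \cite{FI72}, and differentiating $\phi$ to remove the Coulomb field is an idea used in \cite{ABB16}. Our Morawetz multiplier is of the kind used in \cite{B08,P19a}. The $r^p$ hierarchy is due to Dafermos-Rodnianski \cite{DR10}, and it was used to absorb a small abelian charge in \cite{V22}. Null forms are estimated by weighted characteristic fluxes as in Luli-Yang-Yu \cite{LYY18}. The law \eqref{eq:balance} is known formally in physics, see \cite{PRS17}.

\section{The gauge invariant estimates on the spheres}\label{sec:sphere}

The following inequalities hold for $\fg$-valued tensors on $\Sp$, with constants independent of the connection:
\begin{equation}\label{eq:sob}
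\|\xi\|_\infty\lesssim\|\xi\|_2,\qquad \|\xi\|_i\lesssim\|\xi\|^{1-i/j}\|\xi\|_j^{i/j},\qquad \|\sD^i\xi\|_{L^{2j/i}}\lesssim\|\xi\|_\infty^{1-i/j}\|\xi\|_j^{i/j},
\end{equation}
where $0<i\le j$. The first follows from $|\slashed\nabla|\xi||\le|\sD\xi|$ and the scalar embeddings $W^{1,4}\subset L^\infty$ and $W^{1,2}\subset L^4$. The other two are Hamilton's inequalities \cite[Section 12]{H82}, whose proofs use only integration by parts and apply to any metric connection. By H\"older's inequality they give
\begin{equation}\label{eq:moser}
\|\sD^{i_1}\xi_1*\dots*\sD^{i_l}\xi_l\|\lesssim\sum_{\nu}\|\xi_\nu\|_j\prod_{\nu'\ne\nu}\|\xi_{\nu'}\|_\infty,\qquad i_1+\dots+i_l\le j .
\end{equation}
For the rest of this section we assume that $\|\phi\|_4\le\delta$, where $\delta$ is sufficiently small.

\begin{Lemma}\label{lem:elliptic}
For a $\fg$-valued one-form $\xi$ and $1\le j\le k+1$,
\begin{equation}\label{eq:elliptic}
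\|\xi\|_1^2\ge\tfrac{15}8\|\xi\|^2,\qquad \|\xi\|_{2j}\lesssim\|H^j\xi\|+\|\xi\|_\infty\|\sigma\|_{2j-2}.
\end{equation}
\end{Lemma}

\begin{proof}
The Weitzenb\"ock formula reads
\begin{equation}\label{eq:weitz}
H\xi=-\sD\dv\xi+\star\sD\curl\xi+\sigma*\xi .
\end{equation}
Pairing it with $\xi$ gives
\[
\|\sD\xi\|^2+\|\xi\|^2\le\|\dv\xi\|^2+\|\curl\xi\|^2+C\delta\|\xi\|^2\le2\|\sD\xi\|^2+C\delta\|\xi\|^2 .
\]
Hence $\|\sD\xi\|^2\ge(1-C\delta)\|\xi\|^2$, which proves the first inequality.

For a tensor $\xi$ of any rank, two integrations by parts give
\[
\|\sD^2\xi\|^2\le\|\sLap\xi\|^2+C\|\sD\xi\|^2+C\|\xi\|\,\|\sD^2\xi\|,
\]
since the curvature is bounded. Thus $\|\xi\|_2\lesssim\|(1-\sLap)\xi\|$. Apply this to $\sD^iH^l\xi$ for $i+2l\le2j-2$ and commute derivatives. The result is
\[
\|\xi\|_{2j}\lesssim\|H^j\xi\|+\|\xi\|_{2j-2}+\sum_{i+l\le2j-2}\|\sD^i\sigma*\sD^l\xi\|.
\]
We estimate the sum by \eqref{eq:moser}. We then absorb $\|\xi\|_{2j-2}$ by \eqref{eq:sob}, using $\|\xi\|\le\|H^j\xi\|$.
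\end{proof}

The next lemma is a quantitative form of the standard fact that magnetic charge is quantized.

\begin{Lemma}\label{lem:gap}
We have $\|\sigma\|_\infty\lesssim\|\sD\sigma\|_\infty\lesssim\|\psi\|_2$.
\end{Lemma}

\begin{proof}
Take polar coordinates $(\vartheta,\varphi)$ about a point $\omega_0$ where $|\sigma|$ is largest. On $\Sp\setminus\{-\omega_0\}$ use the gauge given by parallel transport along meridians. Then
\[
A_\vartheta=0,\qquad A_\varphi=\int_0^\vartheta\sigma\sin\vartheta'\,d\vartheta',\qquad |\sigma-\sigma(\omega_0)|\le\pi\|\sD\sigma\|_\infty .
\]
The holonomy around a circle $\vartheta=\mathrm{const}$ equals $I-\int_0^{2\pi}A_\varphi\,d\varphi+O(\|\sigma\|_\infty^2)$. As $\vartheta\to\pi$ the circle shrinks to a point, so the holonomy tends to $I$. Hence $|\int\sigma\,dS|\lesssim\|\sigma\|_\infty^2$ in this gauge. It follows that $|\sigma(\omega_0)|\lesssim\|\sD\sigma\|_\infty+\delta\|\sigma\|_\infty$, and the last term is absorbed.
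\end{proof}

We can now estimate the commuted equations. Let $\psi_j=H^j\psi$.

\begin{Proposition}\label{prop:commuted}
For $0\le j\le k$ we have $\|\psi\|_{2j}\lesssim\|\psi_j\|$ and $P\psi_j=N_j'+N_j$, where
\begin{align}
\|N_j'\|&\lesssim V\|\psi\|_2\|\psi_j\|,\label{eq:Nprime}\\
\|N_j\|&\lesssim\|\alpha\|_5\|D_\bL\psi_j\|+\|\balpha\|_5\|D_L\psi_j\|+\|\alpha\|_5\|\balpha\|_5\|\psi_j\|.\label{eq:Nhigh}
\end{align}
If $j\le2$, then
\begin{equation}\label{eq:Nlow}
\|N_j\|\lesssim\min\big(\|\alpha\|_5\|D_\bL\psi_j\|,\ \|\balpha\|_5\|D_L\psi_j\|\big).
\end{equation}
\end{Proposition}

\begin{proof}
For $j\ge1$, Lemma \ref{lem:gap} gives $\|\sigma\|_{2j}\lesssim\|\psi\|_{2j}$. Since $\|\psi\|_\infty\lesssim\delta$, the bound $\|\psi\|_{2j}\lesssim\|\psi_j\|$ follows from \eqref{eq:elliptic}.

Write $P\psi_j=H^jP\psi+[W,H^j]\psi$. By \eqref{eq:Wcomm}, the commutator is a sum of contractions of
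\[
\sD^i\big(\balpha*D_L\sD^l\psi+\alpha*D_\bL\sD^l\psi+V\sD\sigma*\sD^l\psi\big),\qquad i+l\le2j-1 .
\]
By \eqref{eq:null} and \eqref{eq:comm},
\begin{equation}\label{eq:DLphi}
D_L\sD^l\phi=\sD^l(-\dv\alpha,\curl\alpha)+\sum_{i+i'=l-1}\sD^i\alpha*\sD^{i'}\phi,
\end{equation}
and similarly for $D_\bL$. Together with \eqref{eq:wave} this gives the decomposition, with
\begin{gather*}
N_j'=V\sum_{i+l\le2j}\sD^i\sigma*\sD^l\psi,\\
N_j=\sum_{i+l\le2j+1}\sD^i\alpha*\sD^l\balpha+\sum_{i+i'+l\le2j-1}\sD^i\alpha*\sD^{i'}\balpha*\sD^l\phi .
\end{gather*}
Now \eqref{eq:Nprime} follows from Lemma \ref{lem:gap}, together with \eqref{eq:moser} if $j\ge1$. Also by \eqref{eq:moser},
\begin{equation}\label{eq:Nmoser}
\|N_j\|\lesssim\|\alpha\|_\infty\|\balpha\|_{2j+1}+\|\balpha\|_\infty\|\alpha\|_{2j+1}+\|\alpha\|_\infty\|\balpha\|_\infty\|\phi\|_{2j}.
\end{equation}

It remains to estimate $\alpha$ and $\balpha$. By \eqref{eq:weitz}, \eqref{eq:null} and \eqref{eq:comm},
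\[
H\alpha=D_L(\sD\rho+\star\sD\sigma)+\phi*\alpha,\qquad H\balpha=D_\bL(-\sD\rho+\star\sD\sigma)+\phi*\balpha .
\]
Apply $H^j$, commute it with $D_L$, and use \eqref{eq:elliptic} and \eqref{eq:moser}. After absorbing $\|\phi\|_\infty\|\alpha\|_{2j}$ we get
\[
\|\alpha\|_{2j+2}\lesssim\|D_L\psi_j\|+\|\alpha\|_\infty\|\phi\|_{2j}.
\]
If $j\le2$ then $\|\phi\|_{2j}\le\delta$, and so $\|\alpha\|_{2j+2}\lesssim\|D_L\psi_j\|$. In general $\|\phi\|_{2j}\lesssim\delta+\|\psi_j\|$, and so
\[
\|\alpha\|_{2j+2}\lesssim\|D_L\psi_j\|+\|\alpha\|_\infty\|\psi_j\| .
\]
The same bounds hold for $\balpha$, with $D_\bL$ in place of $D_L$. Inserting them in \eqref{eq:Nmoser} proves \eqref{eq:Nhigh} and \eqref{eq:Nlow}.
\end{proof}

We will also use the following transport inequalities, which follow directly from \eqref{eq:null}, \eqref{eq:comm} and \eqref{eq:moser}:
\begin{align}
\big|\bL\|\alpha\|_5\big|+\big|L\|\balpha\|_5\big|&\lesssim V\|\psi\|_5+\|\alpha\|_5\|\balpha\|_5,\label{eq:transalpha}\\
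\big|L\|\phi\|_4\big|+\big|L\|\psi\|_2\big|&\lesssim\|\alpha\|_5,\qquad \big|\bL\|\psi\|_2\big|\lesssim\|\balpha\|_5 .\label{eq:transphi}
\end{align}

\section{Compatible data and the bootstrap assumptions}\label{sec:data}

There are many data satisfying \eqref{eq:constraint} and \eqref{eq:data}. For example, let $A_x=0$, and let $A_B$ and $F_{tB}$ be small, smooth, supported in $|x|\le1$, and otherwise arbitrary. Choose a small $\q_0\in\fg$ and integrate \eqref{eq:constraint}, with $\rho=\q_0$ for $x\ge1$. Then $\rho=\rho_-(\omega)$ for $x\le-1$. If $|Q|<M$, then $V$ decays exponentially as $x\to-\infty$, and \eqref{eq:data} holds. If $|Q|=M$, add $\chi(x)\slashed\nabla_B\varphi$ to $F_{tB}$, where $\chi\in C_0^\infty(-3,-2)$ has integral one and $\rho_-+\Delta_{\Sp}\varphi$ is constant. Then $\psi=0$ for $x\le-3$, and again \eqref{eq:data} holds.

Now fix any solution whose data satisfy \eqref{eq:data}. By \eqref{eq:DLphi} and \eqref{eq:moser}, at $t=0$ and for $j\le k$,
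\begin{equation}\label{eq:datapsi}
\|\psi_j\|\lesssim\epsilon,\qquad \|D_L\psi_j\|+\|D_\bL\psi_j\|+V^{1/2}\|\psi_j\|_1\lesssim\epsilon\lr{x}^{-3/2}.
\end{equation}
We work in the compact triangle $\mc{D}=\{(t,x):0\le t\le T-|x|\}$. Until the bootstrap argument is closed, all integrals and suprema are restricted to $\mc{D}$, so they are finite. Define
\[
\fa(v)=\sup_u\|\alpha\|_5,\qquad \fb(u)=\sup_v\|\balpha\|_5 .
\]
The bootstrap assumptions are
\begin{gather}
\|\phi\|_4\le\delta\quad\text{in }\mc{D},\qquad \|\psi\|_2\le\delta\lr{t}^{-3/4}\quad\text{for }|x|\le1,\label{eq:boot1}\\
\int\lr{v}^{3/2}\fa(v)^2\,dv+\int\lr{u}^{3/2}\fb(u)^2\,du\le\delta^2 .\label{eq:boot2}
\end{gather}
In particular $\int\fa\,dv+\int\fb\,du\lesssim\delta$. Implicit constants do not depend on $T$, $\delta$ or $\epsilon$.

\section{Energy and Morawetz estimates for $P$}\label{sec:energy}

Let $\Psi$ be a smooth $\fg$-valued one-form on the spheres, or a pair of them. Write
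\[
a=\|D_L\Psi\|,\qquad b=\|D_\bL\Psi\|,\qquad c=\|\Psi\|_1,\qquad m=\|\Psi\|^2 .
\]
The flux densities through $u=\mathrm{const}$ and $v=\mathrm{const}$ are
\[
\mc{E}_p=\lr{x_+}^pa^2+\lr{x_-}^pVc^2,\qquad \bE_p=\lr{x_-}^pb^2+\lr{x_+}^pVc^2 .
\]
For $x\ge0$ the bulk density is
\[
\mc{K}_p=\min(x^2,1)\Big(\lr{x}^{p-1}(a^2+Vc^2)+\lr{x}^{-1-\gamma}b^2\Big)+\ind_{\{|x|\le1\}}\big(\|D_x\Psi\|^2+m\big),
\]
and for $x\le0$ it is the same with $a$ and $b$ interchanged. Note that $\mc{K}_p\gtrsim\lr{x}^{p-1}Vm$ everywhere. With all integrals restricted to $\mc{D}(s_1,s_2)=\mc{D}\cap\{s_1\le\tau\le s_2\}$, set
\[
\mc{F}_p(s_1,s_2)=\sup_u\int\mc{E}_p\,dv+\sup_v\int\bE_p\,du,\qquad \mc{B}_p(s_1,s_2)=\iint\mc{K}_p\,du\,dv .
\]
For $s\ge0$ the energy on $\{\tau=s\}$ is
\[
E_p(s)=\int_{u=s,\ x\ge0}\mc{E}_p\,dv+\int_{v=s,\ x\le0}\bE_p\,du .
\]
We always take $s_1\ge0$ or $s_1=-\infty$ in the energy estimates. The initial energy $I_p$ of $\mc{D}(s_1,s_2)$ is $E_p(s_1)$ in the first case. In the second case it is the integral of $\mc{E}_p+\bE_p$ over $\{t=0,\ \tau\le s_2\}$. Finally let
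\[
X_p=\lr{x_+}^pa+\lr{x_-}^pb+V\|\Psi\| .
\]

\begin{Proposition}\label{prop:linear}
Assume \eqref{eq:boot1} and \eqref{eq:boot2} with $\delta$ small, and let $\gamma\le p\le2-\gamma$. Suppose that $P\Psi=N'+N$, with $\|N'\|\lesssim V\|\psi\|_2\|\Psi\|$. Then on $\mc{D}(s_1,s_2)$
\begin{equation}\label{eq:linear}
\mc{F}_p+\mc{B}_p\lesssim I_p+\iint\|N\|X_p .
\end{equation}
If moreover $p\ge1$ and $s_1\ge0$, then
\begin{equation}\label{eq:linear2}
\int_{s_1}^{s_2}E_{p-1}(s)\,ds\lesssim I_p+\iint\|N\|X_p+\iint_{|x|\le1}c^2 .
\end{equation}
\end{Proposition}

\begin{proof}
\emph{The identity.} Let $(\cdot,\cdot)$ be the inner product of $L^2(\Sp)$. Pair $P\Psi$ with $D_L\Psi$, $D_\bL\Psi$ and $\Psi$. By \eqref{eq:comm},
\begin{align*}
\bL(a^2)+VL(c^2)&=2\big(P\Psi+V[\rho,\Psi],D_L\Psi\big)+2V\big(\sD\Psi,[\alpha,\Psi]\big),\\
L(b^2)+V\bL(c^2)&=2\big(P\Psi-V[\rho,\Psi],D_\bL\Psi\big)+2V\big(\sD\Psi,[\balpha,\Psi]\big),\\
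L\bL m-2(D_L\Psi,D_\bL\Psi)+2Vc^2&=2(P\Psi,\Psi).
\end{align*}
Multiply these by functions $g_+(x)$, $g_-(x)$ and $w(x)$, and add. This gives
\begin{equation}\label{eq:identity}
\bL J+L\underline{J}+K=2\mc{R},
\end{equation}
where
\begin{align*}
J&=g_+a^2+g_-Vc^2+\tfrac12(wLm-w'm),\qquad \underline{J}=g_-b^2+g_+Vc^2+\tfrac12(w\bL m+w'm),\\
K&=g_+'a^2-g_-'b^2-2w(D_L\Psi,D_\bL\Psi)+\Big(2wV-\big((g_+-g_-)V\big)'\Big)c^2-w''m,\\
\mc{R}&=\big(P\Psi,\,g_+D_L\Psi+g_-D_\bL\Psi+w\Psi\big)+V\big([\rho,\Psi],\,g_+D_L\Psi-g_-D_\bL\Psi\big)\\
&\qquad+V\big(\sD\Psi,[g_+\alpha+g_-\balpha,\Psi]\big).
\end{align*}

\emph{The multipliers.} We use four choices of $(g_+,g_-,w)$. By Lemma \ref{lem:V} we can fix $R\ge2$ such that $R^{2\gamma}\ge12/\gamma$ and $-xV'\ge(2-\gamma/2)V$ for $|x|\ge R$.

(a) Take $(f,-f,V)$, where $f=1/r_0-1/r$. Then $f'=V$, and
\[
K=4V\|D_x\Psi\|^2-2fV'c^2-V''m .
\]
We have $c^2\ge\frac{15}8m$ by Lemma \ref{lem:elliptic}, and $-fV'\ge0$ by Lemma \ref{lem:morawetz}. Hence
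\[
K\ge4V\|D_x\Psi\|^2-\tfrac2{15}fV'c^2+\big(-\tfrac72fV'-V''\big)m .
\]
By Lemma \ref{lem:morawetz}, $K\ge0$ everywhere, and $K\gtrsim\|D_x\Psi\|^2+x^2c^2+m$ on every compact interval.

(b) Take $(0,0,-x^2\chi)$, where $0\le\chi\in C_0^\infty$ and $\chi=1$ on $[-R,R]$. Then $K$ has compact support in $x$, and
\[
K=2x^2\chi\big(\|D_t\Psi\|^2-\|D_x\Psi\|^2-Vc^2\big)+(x^2\chi)''m .
\]

(c) Take $(\zeta(x),\zeta(-x),0)$, where $\zeta\ge0$ is smooth, $\zeta=0$ on $[-1,1]$, $\zeta=x^p$ for $x\ge R$, and $\zeta=|x|^{-\gamma}$ for $x\le-R$. For $x\ge R$ we have
\[
-\big((x^p-x^{-\gamma})V\big)'\ge\frac Vx\Big(\frac\gamma2x^p-3x^{-\gamma}\Big)\ge\frac\gamma4x^{p-1}V,
\]
so that $K\ge px^{p-1}a^2+\gamma x^{-1-\gamma}b^2+\frac\gamma4x^{p-1}Vc^2\gtrsim\mc{K}_p$. In the same way $K\gtrsim\mc{K}_p$ for $x\le-R$. For $1\le|x|\le R$ we have $|K|\lesssim a^2+b^2+c^2$, and $K=0$ for $|x|\le1$.

(d) Take $(1,1,0)$. Then $K=0$.

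We use the sum (c)\,$+\,C_1$(b)\,$+\,C_2$(a)\,$+\,C_3$(d), where $C_1$, $C_2$, $C_3$ are chosen large in this order. Since $|w|+|w'|\lesssim V\lesssim1$ independently of $C_3$, we obtain
\[
J\sim\mc{E}_p,\qquad \underline{J}\sim\bE_p,\qquad K\gtrsim\mc{K}_p,\qquad g_\pm\sim\lr{x_\pm}^p .
\]
Integrate \eqref{eq:identity} over the sets $\mc{D}(s_1,s_2)\cap\{u\le u_0\}$ and $\mc{D}(s_1,s_2)\cap\{v\le v_0\}$. Their past boundaries lie in $\{\tau=s_1\}$ if $s_1\ge0$, and in $\{t=0\}$ if $s_1=-\infty$. Their future boundaries are null and contribute with a good sign. Hence
\[
\mc{F}_p+\mc{B}_p\lesssim I_p+\iint|\mc{R}| .
\]

\emph{The error terms.} The contribution of $N$ to $|\mc{R}|$ is $\lesssim\|N\|X_p$. The last term in $\mc{R}$ is $\lesssim\fa\,\bE_p+\fb\,\mc{E}_p$, so its integral is $\lesssim\delta\mc{F}_p$. This leaves the terms containing $\rho$ and $N'$.

For $x\ge1$, these are bounded by a constant times
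\[
\delta Vc\,(x^pa+b+Vc)\lesssim\delta\,x^{(p-1)/2}V^{1/2}c\,\big(x^{(p-1)/2}a+x^{-(1+p)/2}b\big)+\delta V^2c^2\lesssim\delta\mc{K}_p .
\]
Here we used $V\lesssim x^{-2}$ and $p\ge\gamma$. The region $x\le-1$ is symmetric.

For $|x|\le1$ we have $g_+D_L-g_-D_\bL=2C_3D_x+2C_2fD_t$, and $|f|\lesssim|x|$. So the term containing $\rho$ is again $\lesssim\delta\mc{K}_p$. By \eqref{eq:boot1}, the term containing $N'$ is bounded there by a constant times
\[
\delta\lr{t}^{-3/4}\|\Psi\|\,(a+b+\|\Psi\|)\lesssim\delta m+\delta\lr{u}^{-3/2}a^2+\delta\lr{v}^{-3/2}b^2 .
\]
Altogether $\iint|\mc{R}|\lesssim\delta(\mc{F}_p+\mc{B}_p)+\iint\|N\|X_p$, which proves \eqref{eq:linear}.

To prove \eqref{eq:linear2}, repeat the argument with $w=-\chi$ in (b). Then
\[
K+C\ind_{\{|x|\le1\}}c^2\gtrsim\mc{K}_p+\ind_{\{|x|\le1\}}(a^2+b^2+c^2).
\]
For $p\ge1$ the right side controls $\mc{E}_{p-1}$ when $x\ge0$, and $\bE_{p-1}$ when $x\le0$.
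\end{proof}

\begin{Lemma}\label{lem:pointwise}
For $p\ge0$, at every point of $\mc{D}$,
\[
\|\Psi\|\lesssim\Big(1+\int_0^{|x|}\lr{y}^{-p}dy\Big)^{1/2}\mc{F}_p(\tau-2,\tau)^{1/2}+\ind_{\{\tau\le1\}}\sup_{t=0}\|\Psi\| .
\]
\end{Lemma}

\begin{proof}
By symmetry let $x\ge0$. Follow the line $u=\tau$ to the past until $t=0$ or $x=-1$. This segment lies in $\mc{D}(\tau-2,\tau)$, and $|L\|\Psi\||\le a$ on it. If $\tau\le1$, it reaches $t=0$. If $\tau>1$, it contains a point with $-1\le x\le0$ at which $m\lesssim\mc{F}_p(\tau-2,\tau)$. In both cases we integrate along the segment and use the Cauchy-Schwarz inequality.
\end{proof}

\section{Decay for all components of the curvature}\label{sec:decay}

We assume \eqref{eq:boot1} and \eqref{eq:boot2}, and indicate the choice of $\Psi$ in square brackets when needed.

\subsection{Decay of the low order energy}

\begin{Proposition}\label{prop:low}
For $\Psi=\psi$, $\gamma\le p\le2-\gamma$ and $s\ge0$ we have
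\[
(\mc{F}_p+\mc{B}_p)(-\infty,\infty)\lesssim\epsilon^2,\qquad (\mc{F}_\gamma+\mc{B}_\gamma)(s,\infty)\lesssim\epsilon^2\lr{s}^{-2+2\gamma}.
\]
\end{Proposition}

\begin{proof}
Let $\Psi=\psi_j$ with $j\le2$. By \eqref{eq:Nlow}, $\|N_j\|X_p\lesssim\fb\,\mc{E}_p+\fa\,\bE_p$. The integral of this is $\lesssim\delta\mc{F}_p$, so \eqref{eq:linear} gives
\begin{equation}\label{eq:lowlinear}
\mc{F}_p+\mc{B}_p\lesssim I_p,\qquad \gamma\le p\le2-\gamma .
\end{equation}
With \eqref{eq:datapsi} this proves the first bound. It also shows that
\begin{equation}\label{eq:mono}
E_p[\psi_j](s')\lesssim E_p[\psi_j](s)\lesssim\epsilon^2,\qquad 0\le s\le s' .
\end{equation}
Next, $\|\psi_j\|_1\le\|\psi_{j+1}\|$. Hence the last term in \eqref{eq:linear2} is bounded by $\mc{B}_p[\psi_{j+1}]$, and for $j\le1$ and $1\le p\le2-\gamma$
\begin{equation}\label{eq:hierarchy}
\int_s^\infty E_{p-1}[\psi_j](s')\,ds'\lesssim E_p[\psi_j](s)+E_p[\psi_{j+1}](s).
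\end{equation}

Take $p=2-\gamma$ in \eqref{eq:hierarchy} and use \eqref{eq:mono}. This gives $E_{1-\gamma}[\psi_j](s)\lesssim\epsilon^2\lr{s}^{-1}$ for $j\le1$. By H\"older's inequality, for the same $j$,
\[
E_{1+\gamma}(s)\le E_{1-\gamma}(s)^{1-2\gamma}E_{2-\gamma}(s)^{2\gamma}\lesssim\epsilon^2\lr{s}^{-1+2\gamma}.
\]
Now take $p=1+\gamma$ and $j=0$ in \eqref{eq:hierarchy}, and use \eqref{eq:mono} again. We get $E_\gamma[\psi](s)\lesssim\epsilon^2\lr{s}^{-2+2\gamma}$. The second bound then follows from \eqref{eq:lowlinear}.
\end{proof}

\subsection{The top order energy}
For $p\in\{\gamma,1+\gamma\}$ define the nondecreasing weights
\[
\theta_\gamma(s)=\lr{s_-}^{-1-\gamma},\qquad \theta_{1+\gamma}(s)=\lr{s}\,\theta_\gamma(s).
\]

\begin{Proposition}\label{prop:top}
For $\Psi=\psi_k$, $p\in\{\gamma,1+\gamma\}$ and $s\in\RR$ we have
\[
(\mc{F}_p+\mc{B}_p)(-\infty,s)\lesssim\epsilon^2\theta_p(s).
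\]
\end{Proposition}

\begin{proof}
Let
\[
Z=\epsilon^2+\max_p\,\sup_s\,\theta_p(s)^{-1}(\mc{F}_p+\mc{B}_p)(-\infty,s),
\]
which is finite since $\mc{D}$ is compact. By \eqref{eq:datapsi}, the initial energy of $\mc{D}(-\infty,s)$ satisfies $I_p\lesssim\epsilon^2\lr{s_-}^{p-2}\le\epsilon^2\theta_p(s)$. By \eqref{eq:Nhigh},
\[
\|N_k\|\lesssim\fb\,\tilde a+\fa\,\tilde b,\qquad\text{where}\quad \tilde a=a+\fa\|\Psi\|,\quad \tilde b=b+\fb\|\Psi\| .
\]
We claim that
\begin{equation}\label{eq:topclaim}
\iint_{\mc{D}(-\infty,s)}\fb\,\tilde a\,X_p\lesssim\delta\,\theta_p(s)Z .
\end{equation}
The term $\fa\,\tilde b$ is treated in the same way, with $x$ replaced by $-x$. Then \eqref{eq:linear} gives $Z\lesssim\epsilon^2+\delta Z$, which proves the proposition.

We first show that, on every line $u=\mathrm{const}$ in $\mc{D}(-\infty,s)$,
\begin{equation}\label{eq:atilde}
\int\lr{x_+}^p\,\tilde a^2\,dv\lesssim\theta_p(s)Z .
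\end{equation}
For $a$ this holds by the definition of $Z$. By Lemma \ref{lem:pointwise} with $p=1+\gamma$, we have $\|\Psi\|^2\lesssim\lr{\tau_+}Z$. Since $t\ge0$, we also have $x_+\le|v|$ and $|\tau|\le|v|$. If $\tau\le s\le0$, then $|v|\ge|s|$ and $\lr{x_+}^p\le\lr{s}^{p-3/2}\lr{v}^{3/2}$. If $\tau\le s$ and $s\ge0$, then $\lr{\tau_+}\le\lr{s}^{p-\gamma}\lr{v}^{1+\gamma-p}$. In both cases
\[
\lr{x_+}^p\lr{\tau_+}\le\theta_p(s)\lr{v}^{3/2},
\]
and \eqref{eq:atilde} follows from \eqref{eq:boot2}.

For the part $\lr{x_+}^pa+V\|\Psi\|$ of $X_p$, we use the Cauchy-Schwarz inequality in $v$, then \eqref{eq:atilde}, and then $\int\fb\,du\lesssim\delta$. This gives the bound in \eqref{eq:topclaim}. It remains to estimate the integral of $\fb\,\tilde a\,\lr{x_-}^pb$.

\emph{The region $x\ge1$.} Here $\tau=u\le s$, so $\int x^{1+\gamma}\tilde a^2dv\lesssim\theta_{1+\gamma}(u)Z\le\lr{u}\theta_\gamma(s)Z$. The integral is therefore bounded by
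\[
\Big(\iint\fb^2x^{1+\gamma}\tilde a^2\Big)^{1/2}\Big(\iint x^{-1-\gamma}b^2\Big)^{1/2}\lesssim\delta\big(\theta_\gamma(s)Z\big)^{1/2}\mc{B}_\gamma(-\infty,s)^{1/2}\lesssim\delta\theta_p(s)Z .
\]

\emph{The region $x\le1$.} For any $S\subset\mc{D}(-\infty,s')$, the Cauchy-Schwarz inequality, \eqref{eq:boot2} and \eqref{eq:atilde} give
\begin{equation}\label{eq:S}
\iint_S\fb\,\tilde a\,\lr{x_-}^pb\lesssim\delta\big(\theta_\gamma(s')Z\big)^{1/2}\Big(\iint_S\lr{u}^{-1-\gamma}\lr{x_-}^{2p}b^2\Big)^{1/2}.
\end{equation}
If $|x|\le1$ on $S$, then $\lr{u}\sim\lr{v}$, and the last integral is $\lesssim\mc{F}_\gamma(-\infty,s')$. If $x\le-1$ on $S$, then $u\ge|x|$. For $p=\gamma$ the last integral is then $\lesssim\mc{B}_\gamma(-\infty,s')$. In these two cases we take $s'=s$.

Finally let $x\le-1$ and $p=1+\gamma$. Here $\tau=v$, and the last integrand in \eqref{eq:S} is $\lesssim\bE_{1+\gamma}$. Split the range $v\le s$ into the interval $[-1,s]$, if $s>-1$, and dyadic intervals covering $v\le\min(s,-1)$. An interval with right endpoint $s'$ has length $\lesssim\lr{s'}$. By \eqref{eq:S} it contributes at most a constant times
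\[
\delta\big(\theta_\gamma(s')Z\big)^{1/2}\big(\lr{s'}\theta_{1+\gamma}(s')Z\big)^{1/2}=\delta\theta_{1+\gamma}(s')Z .
\]
Since $\theta_{1+\gamma}(s')=\lr{s'}^{-\gamma}$ for $s'\le0$, the sum is $\lesssim\delta\theta_{1+\gamma}(s)Z$. This proves \eqref{eq:topclaim}.
\end{proof}

\subsection{Closing the bootstrap}

\begin{Proposition}\label{prop:close}
We have $\|\phi\|_4\lesssim\epsilon$, and
\begin{gather}
\|\psi\|_5\lesssim\epsilon\,\lr{\tau_+}^{-1+2\gamma}\lr{x}^{1/2},\label{eq:psi5}\\
\int\lr{v}^{2-4\gamma}\fa(v)^2\,dv+\int\lr{u}^{2-4\gamma}\fb(u)^2\,du\lesssim\epsilon^2 .\label{eq:ab}
\end{gather}
\end{Proposition}

\begin{proof}
Let $\eta=5/(2k)\le\gamma/2$. By \eqref{eq:sob} and Proposition \ref{prop:commuted},
\begin{equation}\label{eq:interp}
\|\psi\|_5\lesssim\|\psi\|^{1-\eta}\|\psi_k\|^\eta .
\end{equation}
Lemma \ref{lem:pointwise} with $p=\gamma$, together with Propositions \ref{prop:low} and \ref{prop:top}, gives
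\[
\|\psi\|\lesssim\epsilon\lr{\tau_+}^{-1+\gamma}\lr{x}^{1/2},\qquad \|\psi_k\|\lesssim\epsilon\lr{x}^{1/2}.
\]
This proves \eqref{eq:psi5}.

Let $d\nu=\lr{x}^{\gamma-1}V\,du\,dv$ and $\lambda=1+t+|x|$, so that $\lambda\lesssim\lr{x}+\tau_+$. Then
\[
\int\lambda^{2-3\gamma}\|\psi\|^2d\nu\lesssim\epsilon^2,\qquad \int\|\psi_k\|^2d\nu\lesssim\epsilon^2 .
\]
In the first integral, the weight $\lr{x}^{2-3\gamma}$ is controlled by $\mc{B}_{2-\gamma}[\psi]$. The weight $\tau_+^{2-3\gamma}$ is controlled by summing the bound for $\mc{B}_\gamma[\psi](s,\infty)$ over dyadic $s$. The second integral is controlled by $\mc{B}_\gamma[\psi_k]$. Since $(2-3\gamma)(1-\eta)\ge2-4\gamma$, \eqref{eq:interp} and H\"older's inequality give
\begin{equation}\label{eq:psi5int}
\int\lambda^{2-4\gamma}\|\psi\|_5^2\,d\nu\lesssim\epsilon^2 .
\end{equation}

Now integrate \eqref{eq:transalpha} along $v=\mathrm{const}$ from $t=0$. Since $\int\fb\,du\lesssim\delta$, Gronwall's inequality gives
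\[
\fa(v)\lesssim\epsilon\lr{v}^{-3/2}+\int V\|\psi\|_5\,du\lesssim\epsilon\lr{v}^{-3/2}+\Big(\int\lr{x}^{\gamma-1}V\|\psi\|_5^2\,du\Big)^{1/2}.
\]
In the last step we used $\int\lr{x}^{1-\gamma}V\,dx<\infty$. As $\lr{v}\le\lambda$, the bound \eqref{eq:ab} for $\fa$ follows from \eqref{eq:psi5int}. The proof for $\fb$ is the same. Finally, \eqref{eq:transphi} gives $\|\phi\|_4\lesssim\epsilon+\int\fa\,dv\lesssim\epsilon$.
\end{proof}

Since $\gamma\le1/8$, Proposition \ref{prop:close} gives \eqref{eq:boot1} and \eqref{eq:boot2} with $C\epsilon$ in place of $\delta$. We fix $\delta$ small enough for all the estimates above, and then take $\epsilon\le\delta/(2C)$. The solution is smooth, so the quantities in the bootstrap assumptions are continuous in $T$, and the assumptions hold for small $T$. They therefore hold for all $T$. Hence Proposition \ref{prop:close} holds in the whole region $t\ge0$, with $\fa$ and $\fb$ now defined by suprema over this region. In particular,
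\begin{equation}\label{eq:tails}
\int_s^\infty\fa\,dv+\int_s^\infty\fb\,du\lesssim\epsilon\lr{s_+}^{-1/2+2\gamma},\qquad s\in\RR .
\end{equation}

\subsection{Proof of Theorem \ref{thm:decay}}
The bound for $\rho$ follows from $\|\phi\|_4\lesssim\epsilon$.

By Lemma \ref{lem:gap} it suffices to prove \eqref{eq:decaypsi} for $\|\psi\|_2$. If $|x|\le\tau$, this is contained in \eqref{eq:psi5}. If $0\le\tau\le|x|$, we integrate \eqref{eq:transphi} along $\tau=\mathrm{const}$ from $x=0$, and use \eqref{eq:psi5} and \eqref{eq:tails}. If $\tau<0$, then $\tau=u$, since $v\ge0$. We then integrate along $u=\mathrm{const}$ from $t=0$, where $\|\psi\|_2\lesssim\epsilon\lr{u}^{-1/2}$ by \eqref{eq:data}. On this line $v\ge|u|$, so \eqref{eq:tails} again gives the result.

By \eqref{eq:null}, $|D_\bL\alpha|+|D_L\balpha|\lesssim V|\psi|$. Integrate along $v=\mathrm{const}$, parametrized by $x'\in[x,v]$. Where $x'\le v/4$ we have $\tau\ge v/2$, and where $x'\ge v/4$ we have $V\lesssim\lr{v}^{-2}$. Hence
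\[
|\alpha|\lesssim\epsilon\lr{v}^{-3/2}+\epsilon\lr{v}^{-1+2\gamma}\int_x^\infty\lr{x'}^{-3/2}dx'+\epsilon\lr{v}^{-2}\int_{-v}^v\lr{u'}^{-1/2+2\gamma}du' .
\]
Since $r\sim\lr{x_+}\le\lr{v}$, this is the bound for $\alpha$ in \eqref{eq:decayalpha}. For $\balpha$ we integrate along $u=\mathrm{const}$. Where $|x'|\ge|u|/4$, we use $|\psi|\lesssim\epsilon$ and $V\lesssim\lr{x'}^{-2}$. Elsewhere $u>0$ and $\tau\ge u/2$, and we use \eqref{eq:psi5}. This completes the proof of \eqref{eq:decayalpha}.

It remains to prove \eqref{eq:horizon}. For $x\le0$ we have $\Omega^2\sim V\sim e^{2\kappa x}$, with $\kappa>0$. By \eqref{eq:transalpha}, Gronwall's inequality and \eqref{eq:psi5},
\[
\|\balpha\|_5\lesssim\epsilon e^{\kappa(x-t)}+\int_0^te^{2\kappa(x-s)}\|\psi(t-s,x-s)\|_5\,ds\lesssim\epsilon V\lr{x}^{1/2}\lr{v}^{-1+2\gamma}.
\]
Here we used $e^{\kappa(x-t)}=e^{2\kappa x}e^{-\kappa v}$ and $\lr{v}\lesssim\lr{s}\lr{(v-2s)_+}$. Integrating the second inequality in \eqref{eq:transphi} from $x=0$ now gives $\|\psi\|_2\lesssim\epsilon\lr{v}^{-1+2\gamma}$ for $x\le0$, $v\ge0$. This bounds $\psi$ and $\sigma$. For $v<0$ we have $\|\psi\|_2\lesssim\epsilon$. With these two bounds, integrating $|D_L\balpha|\lesssim V|\psi|$ as above gives $|\balpha|\lesssim\epsilon V\lr{v}^{-1+2\gamma}$. \qed

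\section{Asymptotics of the potential at null infinity}\label{sec:null}

In this section we prove Theorem \ref{thm:null}. Parallel transport along $L=2\p_v$ from $t=0$ defines a smooth gauge with $A_v=0$. In this gauge
\begin{equation}\label{eq:Lgauge}
LA_B=\alpha_B,\qquad LA_u=-V\rho,\qquad L\phi=(-\dv\alpha,\curl\alpha),\qquad L\balpha=V(\sD\rho-\star\sD\sigma).
\end{equation}
By Proposition \ref{prop:close}, the right sides and their first two $\sD$ derivatives are integrable in $v$, in the norm $\|\cdot\|_\infty$ and locally uniformly in $u$. The operators $\slashed\nabla^j$ and $\sD^j$ differ by terms that contain at most $j-1$ derivatives of $A_B$. By induction on $j\le2$, the first equation shows that $A_B$ converges in $C^2(\Sp)$ as $v\to\infty$, locally uniformly in $u$. The other equations then give the same for $A_u$, $\phi$ and $\balpha$.

Let $h(u,\omega)\in G$ solve $\p_uh=-(\lim_{v\to\infty}A_u)h$, with $h(0,\omega)=I$. Then $h$ is $C^1$ in $u$, with values in $C^2(\Sp)$. After the gauge transformation by $h$ we still have $A_v=0$ and \eqref{eq:Lgauge}. All the limits exist in $C^1(\Sp)$, and the limit of $A_u$ is zero. Thus, integrating along $u=\mathrm{const}$,
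\begin{equation}\label{eq:Au}
A_u=\int_x^\infty V\rho\,dx',\qquad\text{while}\qquad \int_x^\infty V\,dx'=\frac1r .
\end{equation}
Hence $|A_u|\lesssim\epsilon/r$. In the same way $|\balpha-\balpha^\infty|\lesssim\epsilon/r$, where $\balpha^\infty$ is the limit of $\balpha$. The first bound in \eqref{eq:nullrate} follows from \eqref{eq:Lgauge} and \eqref{eq:tails}.

Since $\bL=2\p_u$, we have
\[
\p_uA_B=\tfrac12\balpha_B+\sD_BA_u,\qquad \p_u\rho=\tfrac12\dv\balpha-[A_u,\rho].
\]
The right sides converge locally uniformly as $v\to\infty$. Hence
\begin{equation}\label{eq:scri}
\p_u\mc{A}_B=\tfrac12\balpha^\infty_B,\qquad \p_u\rho_\infty=\tfrac12\big(\slashed\nabla^B\balpha_B^\infty+[\mc{A}^B,\balpha_B^\infty]\big).
\end{equation}
This gives the second bound in \eqref{eq:nullrate}, and \eqref{eq:balance}. \qed

\section{Asymptotics in the interior}\label{sec:interior}

We conclude with the proof of Theorem \ref{thm:interior}. The field $\balpha^\infty$ and its first two covariant derivatives with respect to $\mc{A}$ are bounded pointwise by $C\fb(u)$. By \eqref{eq:scri} and \eqref{eq:tails}, $\mc{A}_B$ and $\rho_\infty$ therefore converge in $C^1(\Sp)$ as $u\to\infty$.

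By \eqref{eq:decaypsi}, the limiting connection is flat, and the limit of $\rho_\infty$ is parallel with respect to it. The sphere is simply connected, so a gauge transformation $h(\omega)$ of class $C^2$ takes the limiting connection to zero. This does not affect Theorem \ref{thm:null}. The limit of $\rho_\infty$ is now a constant $\q\in\fg$, with $|\q|\lesssim\epsilon$. For $u\ge0$ we have
\[
|\mc{A}_B|+|\rho_\infty-\q|\lesssim\int_u^\infty\fb\,du'\lesssim\epsilon\lr{u}^{-1/2+2\gamma}.
\]
Together with \eqref{eq:nullrate}, this proves \eqref{eq:coulombrate} for $A_B$ and $\rho$. The bound for $A_u$ then follows from \eqref{eq:Au}, since $\tau$ is nondecreasing towards the future along $u=\mathrm{const}$.

Finally, we integrate \eqref{eq:balance} over $[u_0,\infty)\times\Sp$. The divergence term integrates to zero on each sphere, and we obtain \eqref{eq:finalcharge}. \qed

\section{Appendix: The estimates for the potential $V$}

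\begin{Lemma}\label{lem:V}
We have $V\lesssim\lr{x}^{-2}$, $|V'|\lesssim V$ and $\liminf_{|x|\to\infty}(-xV'/V)\ge2$. If $|Q|<M$, then $V\sim e^{2\kappa x}$ for $x\le0$, with $\kappa>0$.
\end{Lemma}

\begin{proof}
We have $V'/V=\p_r\Omega^2-2\Omega^2/r$, which is bounded. As $x\to\infty$ we have $r/x\to1$, so $x^2V\to1$ and $-xV'/V\to2$.

Now let $x\to-\infty$. If $|Q|<M$, put $2\kappa=\p_r\Omega^2(r_+)>0$. Then $2\kappa x=\ln(r-r_+)+O(1)$, so $V\sim e^{2\kappa x}$ and $-xV'/V\to\infty$. If $|Q|=M$, then $\Omega=1-M/r$ and $|x|(r-M)\to M^2$. So again $x^2V\to1$ and $-xV'/V\to2$.
\end{proof}

\begin{Lemma}\label{lem:morawetz}
Let $f=1/r_0-1/r$. Then $f'=V$, the function $-fV'$ is nonnegative and comparable to $x^2$ on compact intervals, and
\[
-\tfrac72fV'-V''>0\qquad\text{for all }x\in\RR .
\]
\end{Lemma}

\begin{proof}
Let $z=r_0/r$ and $\beta=2Q^2/r_0^2$. The equation for $r_0$ says that $3M/r_0=1+\beta$. Hence
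\[
U:=r_0^2V=z^2\Omega^2,\qquad \Omega^2=1-\tfrac23(1+\beta)z+\tfrac12\beta z^2 .
\]
With $y=z(1-\beta z)$ we find
\[
U_z=2(1-z)y,\qquad U_{zz}=2(1-z)(1-2\beta z)-2y .
\]
Since $dz/dx=-r_0V$ and $f=(1-z)/r_0$, we get $f'=V$ and
\begin{equation}\label{eq:fV}
-fV'=2r_0^{-2}V(1-z)^2y,\qquad V''=r_0^{-2}V\,(U_z^2+UU_{zz}).
\end{equation}

Because $|Q|\le M$, we have $r_0\ge2M$, and so $0\le\beta z\le M/r<1$. Thus $y>0$, which proves the statement about $-fV'$. It also follows that $|1-2\beta z|\le1$. Moreover $\Omega^2\le(1-M/r)^2\le(1-\beta z)^2$, that is, $U\le y^2$. Finally, $\Omega^2\ge0$ gives $z\le\frac32+\frac34\beta z^2$, so $y\le\frac32$. Therefore
\[
U_z^2+UU_{zz}\le6(1-z)^2y+2|1-z|\,y\sqrt U-2yU\le7(1-z)^2y-yU .
\]
By \eqref{eq:fV}, this says that $-\frac72fV'-V''\ge yV^2>0$.
\end{proof}

\end{document}
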